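# The Gurevich–Howe rank conjectures in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gurevich–Howe rank conjectures for symplectic, unitary and orthogonal groups over every finite field, including those of characteristic 2, and for representations in every non-defining characteristic. The low-rank conjecture has exactly two exceptions, $U_3(2)$ and $Sp_6(2)$. We also identify each low-rank layer of the module category with the modules of smaller classical groups. This parametrizes all irreducible cross-characteristic representations of degree up to about $|G|^{1/4}$ and gives their degrees asymptotically. The proofs do not use Lusztig's classification.

## 1. Introduction

### 1.1 Three ranks

Let $q$ be a power of any prime $p$. Let $V$ be a finite-dimensional $K$-space with a nondegenerate form $\langle\,,\rangle$ of one of the types below. Let $G$ be its full isometry group and $n$ its Witt index, and write $\dim V=2n+d$.

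| Type | $K$ | Form on $V$ | Partner forms | $G^\circ$ | $r$ |
|---|---|---|---|---|---|
| Sp | $\mathbb F_q$ | alternating | quadratic | $Sp(V)$ | $n$ |
| U | $\mathbb F_{q^2}$ | skew-hermitian | hermitian | $SU(V)$ | $n$ |
| O | $\mathbb F_q$ | polar form of a quadratic form | alternating | $\Omega(V)$ | $2\lfloor n/2\rfloor$ |

In type O, isometries preserve the quadratic form, and "isotropic" means totally singular. The group $\Omega(V)$ is the kernel of the determinant and spinor norm for odd $q$, and of the Dickson invariant for even $q$. Put $\Delta=G/G^\circ$.

Modules are finite-dimensional over an algebraically closed field $F$ of characteristic different from $p$.

**$U$-rank.** For a maximal isotropic subspace $X$, the characters of the abelian $p$-group $U_X=\{g\in G:(g-1)V\subset X\}$ are indexed by the partner forms on $X$. The $U$-rank $\operatorname{rk}_U\pi$ is the largest rank of a form occurring in $\pi|_{U_X}$. It is at most $r$, and is called *low* if it is less than $r$.

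**Theta rank.** The *basic modules* are the following, reduced modulo $\operatorname{char}F$ when necessary.

- Type Sp, $q$ odd: the two Weil modules of dimension $q^n$, of weight 1.
- Type U: the Weil module $\zeta$ with character $(-1)^{\dim V}(-q)^{\dim\ker(g-1)}$, of weight 1.
- Type O: the permutation module $F[V]$, of weight 2.
- Type Sp, $q$ even: $F[V]$ and the restriction of $\zeta$ from $U_{2n}(q)$, each of weight 2.

For simple $\pi$, let $\operatorname{rk}_\Theta\pi$ be the least $k$ such that $\pi$ is a composition factor of some $\chi\otimes\omega_1\otimes\dots\otimes\omega_m$. Here $\chi$ is a character of $\Delta$ and the $\omega_i$ are basic modules of total weight $k$. Such a $k$ exists, because $F[V]$ has the Brauer character of a product of basic modules and $F[V]^{\otimes\dim V}$ contains the regular module.

For $F=\mathbb C$ and $q$ odd, this is the tensor rank of [GH2], which equals the theta rank of [Pa]. For even $q$ the choice of basic modules follows [GLT1, GLT2].

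**Asymptotic rank.** Let $G_m$ be the isometry group of the sum of $V$ and $m$ hyperbolic planes. Then $\operatorname{rk}_A\pi$ is the least $k$ such that, for all large $m$, $\pi$ is a composition factor of the restriction of a simple $G_m$-module of $U$-rank at most $k$.

### 1.2 Previous work

For $F=\mathbb C$ and $q$ odd, Gurevich and Howe [GH1, GH2] constructed low-rank representations by their eta correspondence, and estimated their degrees in type Sp. They conjectured that $\operatorname{rk}_A=\operatorname{rk}_\Theta$ always, and that $\operatorname{rk}_U=\operatorname{rk}_\Theta$ whenever the $U$-rank is low.

In that setting Pan [Pa] proved that the ranks agree when $\operatorname{rk}_\Theta\le n$ or $\operatorname{rk}_U\le n/2$, and treated a parabolic variant of $\operatorname{rk}_A$. Kriz [Kr] proved the low-rank conjecture for $Sp_{2n}(q)$, $q$ odd, by computing the Howe correspondence in Lusztig's parameters.

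Kriz credits similar results in type A to Guralnick, Larsen and Tiep, and in types B and D to Larsen and Tiep; see [GLT1, GLT2, LT] for this circle of work. It concerns complex characters, and its results on $U$-rank and Howe duality for orthogonal groups assume $q$ odd. Larsen and Tiep [LT] remark that they do not know the relation between Howe duality and Lusztig's parameters for even $q$.

For arbitrary $F$, the classifications known to me cover only the first few ranks, that is, degrees $q^{O(n)}$. See [GMST] for symplectic and unitary groups, [GT] for $Sp_{2n}(2^f)$, and [MM] for orthogonal groups.

### 1.3 Results

Call $U_3(2)$ and $Sp_6(2)$ *exceptional*.

**Theorem A.** *Let $\pi$ be a simple $FG$-module.*

1. *If $G$ is not exceptional, then $\operatorname{rk}_U\pi=\min(\operatorname{rk}_\Theta\pi,\,r)$.*
2. *For every $G$, we have $\operatorname{rk}_A\pi=\operatorname{rk}_\Theta\pi$.*

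Part 1 fails for both exceptional groups (§9).

A *partner space* is a $K$-space $W$ with a nondegenerate partner form $\gamma$. Its isometry group is denoted $G_W$. Let $\mathcal C_k$ be the category of $FG$-modules of $U$-rank at most $k$, and put $\mathcal C_{-1}=0$.

**Theorem B.** *Suppose $G$ is not exceptional and $0\le k<r$. The Serre quotient satisfies*
$$\mathcal C_k/\mathcal C_{k-1}\ \simeq\ \bigoplus_W F[G_W\times\Delta]\text{-mod},$$
*where $W$ runs over the isometry classes of $k$-dimensional partner spaces. In particular, the simple modules of $U$-rank $k$ are in bijection with the triples $(W,\sigma,\chi)$, where $\sigma$ is a simple $FG_W$-module and $\chi\in\operatorname{Hom}(\Delta,F^\times)$.*

Write $\eta(W,\sigma,\chi)$ for the simple module attached to a triple.

**Theorem C.** *In the situation of Theorem B, put*
$$D=\frac{\dim\sigma}{|G_W|}\,|K|^{kd/2}\prod_{i=0}^{k-1}\bigl(|K|^n-|K|^i\bigr).$$
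*Then*
$$D\le\dim\eta(W,\sigma,\chi)\le(1+48\,q^{k-n})\,D.$$
*Every simple $FG$-module of dimension less than $|U_X|/12$ is some $\eta(W,\sigma,\chi)$ with $\dim W<r$.*

In the three types, $|U_X|$ equals $q^{n(n+1)/2}$, $q^{n^2}$ and $q^{n(n-1)/2}$. This is $|G|^{1/4+o(1)}$ as $n\to\infty$.

**What is new.** For coefficients of positive characteristic, the theorems cover all low ranks, with no condition on $\operatorname{char}F\ne p$. For symplectic and orthogonal groups with $q$ even, they are new even over $\mathbb C$. In the known complex cases we obtain a uniform elementary proof.

The Heisenberg group argument of §6 goes back to Howe [Ho] and Li [Li] over local fields, and related arguments occur in [GMST, GT]. The main new step is Proposition 5.1, which is proved by walking through the maximal isotropic subspaces.

We use the basic theory of Weil representations [Ge], together with Witt's theorem and the standard generation theorems for classical groups [Ta].

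## 2. Forms and eigenspaces

A "form" on an isotropic subspace always means a partner form. For a quadratic form $\beta$, write $\beta(x,y)=\beta(x+y)-\beta(x)-\beta(y)$. In the other cases write $\beta(x)=\beta(x,x)$. Put
$$\operatorname{rad}\beta=\{x:\beta(x)=0,\ \beta(x,\cdot)=0\},\qquad \operatorname{rank}\beta=\operatorname{codim}\operatorname{rad}\beta.$$
We call $\beta$ *nondegenerate* if $\beta(\cdot,\cdot)$ is. A form with zero radical is nondegenerate, unless it is a quadratic form in odd dimension and $q$ is even.

If $\beta$ is a form on $Z'$ and $Z\subset Z'$, then
$$\operatorname{rank}\beta|_Z\le\operatorname{rank}\beta,\quad\text{with equality iff } Z+\operatorname{rad}\beta=Z'. \tag{2.1}$$

Take $\langle\,,\rangle$ linear in the first variable. Put $\epsilon=1$ in type O and $\epsilon=-1$ otherwise. For isotropic $Z$, let $U_Z=\{g\in G:(g-1)V\subset Z\}$. This is the pointwise stabilizer of $Z^\perp$. It lies in $G^\circ$ and is generated by the maps
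$$s(x,y):v\mapsto v+\langle v,x\rangle y-\epsilon\langle v,y\rangle x\qquad(x,y\in Z)$$
and, in types Sp and U,
$$t(x,a):v\mapsto v+a\langle v,x\rangle x\qquad(x\in Z,\ a\in\mathbb F_q).$$
In coordinates, $U_Z$ is the additive group of symmetric, hermitian or alternating matrices.

Fix a nontrivial character $\psi:\mathbb F_q\to F^\times$, and let $\operatorname{Tr}=\operatorname{Tr}_{K/\mathbb F_q}$. The characters of $U_Z$ correspond bijectively to the forms $\beta$ on $Z$ by
$$\psi_\beta(s(x,y))=\psi(\operatorname{Tr}\beta(x,y)),\qquad \psi_\beta(t(x,a))=\psi(a\beta(x)).$$
Let $e_{Z,\beta}\in FU_Z$ be the idempotent of $\psi_\beta$, and put $\pi_{Z,\beta}=e_{Z,\beta}\pi$. For isotropic $Z\subset Z'$ and $g\in G$,
$$e_{Z,\beta}=\sum_{\beta'|_Z=\beta}e_{Z',\beta'},\qquad g\,e_{Z,\beta}\,g^{-1}=e_{gZ,g\beta}. \tag{2.2}$$
Consequently $\pi_{Z,\beta}=0$ whenever $\operatorname{rank}\beta>\operatorname{rk}_U\pi$.

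Let $P_Z$ be the stabilizer of $Z$. Let $N_Z$ be the subgroup acting trivially on $Z$ and on $Z^\perp/Z$. The map $g\mapsto(g-1)|_{Z^\perp}$ gives
$$N_Z/U_Z\cong\operatorname{Hom}_K(Z^\perp/Z,Z). \tag{2.3}$$
For a line $Z=Kz$ we write $N_z$ and $U_z$. If $r>0$, the groups $N_z$ generate $G^\circ$.

**Lemma 2.1.** *In type Sp with $q$ even, every $U$-rank $k<n$ is even.*

*Proof.* Suppose $\operatorname{rk}_U\pi=k<n$ is odd. Restrict an occurring form of rank $k$ to a complement $Y$ of its radical. This gives a form $\gamma$ on $Y$ with $\operatorname{rad}\gamma=0$ and $\pi_{Y,\gamma}\neq0$. Since $k$ is odd, there is $y\in Y$ with $\gamma(y,\cdot)=0$ and $\gamma(y)\ne0$.

Let $x\in Y^\perp$. Any extension $\beta$ of $\gamma$ to $Y+Kx$ occurring in $\pi$ has rank $k$, so $\beta(y,x)=0$ by (2.1). Hence $s(y,x)$ acts trivially on $\pi_{Y,\gamma}$. For $x,x'\in Y^\perp$ we have
$$s(y,x)\,s(y,x')=s(y,x+x')\,t(y,\langle x',x\rangle).$$
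As $k<n$, the scalar $\langle x',x\rangle$ takes every value. Thus $\psi(a\gamma(y))=1$ for all $a$, a contradiction. ∎

## 3. Oscillator modules

Let $(W,\gamma)$ be a partner space of dimension $k$. We say that a module $\omega$ of dimension $|K|^{k\dim V/2}$ has *type $W$* if, for every isotropic $Z$, there is a decomposition into subspaces of equal dimension
$$\omega=\bigoplus_{T\in\operatorname{Hom}_K(Z,W)}\omega_T$$
such that $g\omega_T=\omega_{Tg^{-1}}$ for $g\in P_Z$, and $U_Z$ acts on $\omega_T$ by $\psi_{T^*\gamma}$.

Such a module has $U$-rank at most $k$. A tensor product of modules of types $W_1$ and $W_2$ has type $W_1\perp W_2$.

Each basic module has a type whose dimension is its weight.

- For the Weil modules of weight 1, this is the mixed Schrödinger model. The module extends to $G\ltimes\operatorname{Heis}(V)$ [Ge], and the $\omega_T$ are the eigenspaces of $Z\subset\operatorname{Heis}(V)$. The element $t(x,a)$ acts on $\omega_T$ by $\psi(ca\,T(x)\overline{T(x)})$ for a constant $c\in\mathbb F_q^\times$. In type Sp the two Weil modules give the two square classes of $c$. Reducing a lattice stable under $G\ltimes\operatorname{Heis}(V)$ preserves this description.

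- For $F[V]$ in types Sp and O, take $\lambda,\mu\in Z^*$. Let $\omega_{\lambda,\mu}$ consist of the functions supported on $\{v:\langle v,\cdot\rangle|_Z=\lambda\}$ with $f(v-z)=\psi(\mu(z))f(v)$ for $z\in Z$. On this space $t(x,a)$ acts by $\psi(a\lambda(x)\mu(x))$, and $s(x,y)$ acts by $\psi(\lambda(x)\mu(y)-\epsilon\lambda(y)\mu(x))$. The type is a hyperbolic plane.

- For $\zeta$ restricted to $Sp(V)$, apply the unitary case to $Z\otimes\mathbb F_{q^2}$. The type is $\mathbb F_{q^2}$ with a multiple of the norm form, which is the anisotropic plane.

Every partner space is an orthogonal sum of these lines and planes. So for every $W$ there is a product $\omega_W$ of basic modules that has type $W$ and total weight $\dim W$. We also obtain
$$\operatorname{rk}_U\pi\le\operatorname{rk}_\Theta\pi\quad\text{for simple }\pi. \tag{3.1}$$

**Standing assumptions for §§4–6.** The group $G$ is not exceptional, $0\le k<r$, and a partner space of dimension $k$ exists. Thus $k$ is even in type O, and in type Sp when $q$ is even. Every form of rank $k$ is nondegenerate modulo its radical. In type O we have $k\le n-2$.

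## 4. The radical acts trivially

**Lemma 4.1.** *Let $\pi\in\mathcal C_k$. Let $\beta$ be a form of rank $k$ on a maximal isotropic subspace $X$, and let $0\ne z\in R=\operatorname{rad}\beta$. Then $N_z$ fixes $\pi_{X,\beta}$ pointwise.*

*Proof.* If $n=1$, then $k=0$ and all transvections act trivially. They generate $G^\circ$, since $G\ne U_3(2)$. So assume $n\ge2$.

Identify $N_z/U_z$ with $z^\perp/Kz$, letting $w$ correspond under (2.3) to $v\mapsto-\epsilon\langle v,w\rangle z$. For isotropic $w\in z^\perp$, the element $s(z,w)$ has class $w$. The characters of this quotient are
$$w\mapsto\psi(\operatorname{Tr}\langle w,u\rangle),\qquad u\in z^\perp/Kz.$$

A vector $\xi\in\pi_{X,\beta}$ is fixed by $U_z$, so it is a sum of $N_z$-eigenvectors $\xi_u$. It is also fixed by $s(z,x)$ for all $x\in X$. Therefore $\xi_u\neq0$ implies $u\in X^\perp/Kz$. The group $U_X$ fixes such $u$, so each $\xi_u$ lies in $\pi_{X,\beta}$.

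Suppose $\xi_u\ne0$ for some $u\in X^\perp\setminus Kz$. We first find a hyperplane $H\subset X$ with
$$z\in H,\qquad u\notin H,\qquad\operatorname{rank}\beta|_H\ge k-1. \tag{4.1}$$

If $\dim R\ge2$, choose $z'\in R\setminus Kz$ and take $H\ni z$ missing both $z'$ and $u$. This is possible because, over any field, some hyperplane misses two given nonzero vectors. By (2.1), $\beta|_H$ has rank $k$.

If $\dim R=1$, then $X/R$ is a nonzero nondegenerate quadratic or hermitian space. Such a space is spanned by its vectors $w$ with $\beta(w)\ne0$, unless it is the hyperbolic quadratic plane over $\mathbb F_2$. That case would give $G=Sp_6(2)$. So we can choose $w\in X$ with $\beta(w)\ne0$, and with $\beta(u,w)\ne0$ if $u\in X$. Put $H=\{x\in X:\beta(x,w)=0\}$. The radical of $\beta|_H$ lies in $Kz+Kw$, and it equals $Kz$ because $\beta(w)\neq0$. This proves (4.1).

The nondegenerate space $H^\perp/H$ contains an isotropic line, so it is spanned by isotropic vectors. Since $u\in H^\perp\setminus H$, there is an isotropic $x'\in H^\perp$ with $\langle x',u\rangle\ne0$. Put $X'=H+Kx'$, and choose $\beta'$ with $e_{X',\beta'}\xi_u\ne0$.

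The action of $U_H$ on $\xi_u$ gives $\beta'|_H=\beta|_H$. The action of the elements $s(z,cx')$, $c\in K$, gives $\beta'(z,x')\ne0$. Thus the plane $Kz+Kx'$ is nondegenerate for $\beta'$, and its orthogonal complement $C$ satisfies $H=C\oplus Kz$. Hence
$$\operatorname{rank}\beta'=2+\operatorname{rank}\beta|_H\ge k+1,$$
which contradicts $\pi\in\mathcal C_k$. ∎

**Corollary 4.2.** *If $Y$ and $Y'$ are complements to $R$ in $X$, then some $g\in G$ fixes $\pi_{X,\beta}$ pointwise and carries $(Y,\beta|_Y)$ to $(Y',\beta|_{Y'})$.*

*Proof.* By (2.3), every map $x\mapsto x+\lambda(x)z$ of $X$, with $\lambda\in(X/R)^*$ and $0\ne z\in R$, is induced by an element of $N_z$. These maps generate $1+\operatorname{Hom}(X/R,R)$. That group preserves $\beta$ and is transitive on the complements of $R$. ∎

## 5. The main step

Let $\mathcal Y$ be the set of pairs $(Y,\gamma)$, where $Y$ is isotropic of dimension $k$ and $\gamma$ is a nondegenerate form on $Y$. By Witt's theorem, the $G$-orbits on $\mathcal Y$ correspond to the isometry classes of $k$-dimensional partner spaces.

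**Proposition 5.1.** *Let $\pi\in\mathcal C_k$. Suppose we are given subspaces $\Gamma(Y,\gamma)\subset\pi_{Y,\gamma}$, for $(Y,\gamma)\in\mathcal Y$, with $g\Gamma(Y,\gamma)=\Gamma(gY,g\gamma)$ for all $g\in G$. Then for any two pairs in $\mathcal Y$,*
$$e_{Y',\gamma'}\,\Gamma(Y,\gamma)\subset\Gamma(Y',\gamma').$$

*Proof.* **Step 1: extending the family.** Let $\beta$ be a form of rank $k$ on an isotropic subspace $Z$. Choose a complement $Y$ to $\operatorname{rad}\beta$ and put
$$\Gamma(Z,\beta)=\Gamma(Y,\beta|_Y)\cap\pi_{Z,\beta}.$$
Let $Z'\supset Z$ be isotropic. The group $U_{Z'}$ fixes $Y$ pointwise, so it preserves $\Gamma(Y,\beta|_Y)$. By (2.1), $Y$ is also a complement to the radical of every rank $k$ extension $\beta'$ of $\beta$ to $Z'$. Using this $Y$ throughout, we get
$$\Gamma(Z,\beta)=\bigoplus_{\beta'|_Z=\beta,\ \operatorname{rank}\beta'=k}\Gamma(Z',\beta'). \tag{5.1}$$
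For maximal $Z$, the definition is independent of $Y$ by Corollary 4.2. By (5.1) with $Z'$ maximal, it is independent of $Y$ for every $Z$.

Put $\Gamma_Z=\bigoplus_\beta\Gamma(Z,\beta)$ and $E_Z=\sum_\beta e_{Z,\beta}$, both over the forms of rank $k$. For $Z\subset Z'$, equations (2.2) and (5.1) give
$$\Gamma_Z\subset\Gamma_{Z'},\qquad E_Z\Gamma_{Z'}=\Gamma_Z,\qquad E_Z=E_ZE_{Z'}\ \text{ on }\pi. \tag{5.2}$$
If $H$ is a hyperplane of $Z$ not containing $\operatorname{rad}\beta$, then $\beta|_H$ has rank $k$, so
$$\Gamma(Z,\beta)\subset\Gamma_H,\qquad e_{Z,\beta}=e_{Z,\beta}E_H. \tag{5.3}$$

It suffices to prove that, for all maximal isotropic $X$ and $X'$,
$$E_{X'}\Gamma_X\subset\Gamma_{X'}. \tag{5.4}$$
Indeed, take $X\supset Y$ and $X'\supset Y'$, and apply $e_{Y',\gamma'}$.

**Step 2: distance.** Put $\delta(X,X')=n-\dim(X\cap X')$. By maximality, the pairing between $X/(X\cap X')$ and $X'/(X\cap X')$ is perfect. So if $H$ is a hyperplane of $X$ containing $X\cap X'$, then
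$$H+(H^\perp\cap X')$$
is maximal isotropic and has distance $\delta(X,X')-1$ from $X'$.

We prove (5.4) by induction on $j=\delta(X,X')$. The case $j=0$ is clear, so let $j\ge1$. Fix $X'$, a form $\beta'$ of rank $k$ on $X'$, and a nonzero $z'\in\operatorname{rad}\beta'$. Such a vector exists because $k<n$. We must show that $e_{X',\beta'}\Gamma_X\subset\Gamma_{X'}$ for every $X$ at distance $j$ from $X'$.

**Step 3: the case $z'\notin X$.** Choose a hyperplane $H'$ of $X'$ containing $X\cap X'$ but not $z'$. By Step 2, $H'$ lies in a maximal isotropic $\hat X$ at distance $j-1$ from $X$. By (5.2), (5.3) and induction,
$$e_{X',\beta'}\Gamma_X=e_{X',\beta'}E_{H'}E_{\hat X}\Gamma_X\subset e_{X',\beta'}E_{H'}\Gamma_{\hat X}=e_{X',\beta'}\Gamma_{H'}\subset\Gamma_{X'}.$$

**Step 4: the case $z'\in X$.** We move one step away from $X'$ and return by a different route. By Step 3, it is enough to show that $\Gamma_X$ lies in the sum of the spaces $\Gamma_{X_2}$ with $\delta(X_2,X')=j$ and $z'\notin X_2$.

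Let $\beta$ have rank $k$ on $X$, and choose $0\ne z\in\operatorname{rad}\beta$. Take a hyperplane $H\subset X$ missing both $z$ and $z'$. Then $\Gamma(X,\beta)\subset\Gamma_H$ by (5.3).

Since $H^\perp/H$ contains a hyperbolic plane, there is a maximal isotropic $X_1\ne X$ containing $H$. As $X=H+Kz'$ is not orthogonal to $X_1$, we have
$$X_1\cap z'^\perp=H. \tag{5.5}$$
Hence $X_1\cap X'=H\cap X'$. This is a hyperplane of $X\cap X'$, so $\delta(X_1,X')=j+1$.

By (5.1), $\Gamma_H$ is a sum of spaces $\Gamma(X_1,\beta_1)$ for which $\beta_1|_H$ has rank $k$. For each such $\beta_1$, (2.1) provides $z_1\in\operatorname{rad}\beta_1\setminus H$. Exactly $|K|^j\ge2$ hyperplanes of $X_1$ contain $X_1\cap X'$ and miss $z_1$. Choose one of them, $H_1$, different from $H$, and put
$$X_2=H_1+(H_1^\perp\cap X').$$
Then $\delta(X_2,X')=j$ and $\Gamma(X_1,\beta_1)\subset\Gamma_{H_1}\subset\Gamma_{X_2}$. By (5.5), $z'$ is not orthogonal to $H_1$. Therefore $z'\notin X_2$, as required. ∎

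Let $A$ be the quotient of $FG$ by the two-sided ideal generated by the $e_{X,\beta}$ with $\operatorname{rank}\beta>k$. Then $\mathcal C_k$ is the category of $A$-modules. Fix $(Y,\gamma)\in\mathcal Y$, with stabilizer $J\subset G$, and put $e=e_{Y,\gamma}$.

**Corollary 5.2.** *The map $eFJ\to eAe$ is surjective. If $(Y',\gamma')\in\mathcal Y$ is not isometric to $(Y,\gamma)$, then $e_{Y',\gamma'}Ae=0$.*

*Proof.* Apply Proposition 5.1 to $\pi=A$. Let $\Gamma(gY,g\gamma)$ be the image of $g\,eFJ$, and let $\Gamma$ be zero off the orbit of $(Y,\gamma)$. Since $e$ commutes with $J$, these spaces are well defined and their sum is $Ae$. ∎

## 6. The algebra $eAe$

Write $W=(Y,\gamma)$ and $N=N_Y$. Choose an isotropic $Y^-$ in duality with $Y$. Put $V'=(Y+Y^-)^\perp$, and let $G'$ be its isometry group. Then
$$J=(G_W\times G')\ltimes N,$$
and $G'N$ is the pointwise stabilizer of $Y$. The Witt index of $V'$ is at least 1, and at least 2 in type O. Hence $G'/G'^\circ\cong\Delta$. Also, $G'^\circ$ is generated by the groups $N_z\cap G'$ for nonzero isotropic $z\in V'$.

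The group $U_Y$ is central in $N$. The commutator pairing on $N/U_Y$, composed with $\psi_\gamma$, comes from the tensor product of $\gamma(\cdot,\cdot)$ with the form on $V'$. It is therefore nondegenerate. By the Stone–von Neumann theorem,
$$eFN\cong\operatorname{End}(S),\qquad\dim S=|K|^{k\dim V'/2},$$
where $S$ is the unique simple $N$-module on which $U_Y$ acts by $\psi_\gamma$.

**Lemma 6.1.** *The module $S$ extends to $J$.*

*Proof.* Put $L=G_W\times G'$.

In type U, use orthonormal coordinates for $\gamma$ and for a hermitian multiple of the form on $V'$. Then $N$ consists of the pairs of matrices $(a,b)$ with $b+b^*+aa^*=0$. The map $(a,b)\mapsto(a,\operatorname{tr}b)$ is an $L$-equivariant homomorphism to the Heisenberg group of the hermitian space of matrices $a$, and $\psi_\gamma$ factors through it. The Weil representation of the unitary group of that space, which exists for every $q$ [Ge], gives the extension.

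In the other types, $L$ acts projectively on $S$ by intertwining operators. Taking determinants shows that the obstruction in $H^2(L,F^\times)$ is killed by $\dim S$, a power of $p$. It therefore vanishes if a Sylow $p$-subgroup of $L$ stabilizes a line in $S$.

Suppose $U_Y\subset B\subset N$ with $[N:B]=\dim S$, and suppose a character $\lambda$ of $B$ extends $\psi_\gamma$. Then $S\cong\operatorname{Ind}_B^N\lambda$, so the $\lambda$-eigenspace of $S$ is a line. It remains to find such a pair $(B,\lambda)$ normalized by a Sylow $p$-subgroup.

In type Sp, take a Lagrangian $R\subset V'$. Put $B=N\cap U_{Y\oplus R}$ and $\lambda=\psi_{\gamma\perp0}|_B$. This pair is normalized by $G_W\times\operatorname{Stab}_{G'}(R)$.

In type O, take a Lagrangian $Y_1$ of $(Y,\gamma)$, and put $B_0=\{g\in N:(g-1)V\subset Y_1+V'\}$. The image of $B_0$ under (2.3) is $\operatorname{Hom}(V',Y_1)$. Also $B_0\cap U_Y=U_{Y_1}$, on which $\psi_\gamma$ is trivial. Take $B=B_0U_Y$, with $\lambda$ trivial on $B_0$. This pair is normalized by $\operatorname{Stab}_{G_W}(Y_1)\times G'$.

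Both normalizing groups contain a Sylow $p$-subgroup of $L$. ∎

Decompose $\omega_W$ with respect to $Y$ as in §3. The summand for $T=\mathrm{id}_Y$ is a $G'N$-module of dimension $\dim S$ on which $U_Y$ acts by $\psi_\gamma$. So it extends $S$. Two extensions to $G'N$ differ by a character of $G'$. After twisting, we may therefore fix an extension $\tilde S$ to $J$ that agrees with this summand on $G'N$.

Let $Z\subset V'$ be isotropic. By (2.1), the rank $k$ extensions of $\gamma$ to $Y\oplus Z$ are the pullbacks $\beta_T$ of $\gamma$ along $y+z\mapsto y+Tz$, for $T\in\operatorname{Hom}(Z,Y)$. By (2.3), $N$ permutes them transitively. Since $U_{Y\oplus Z}\subset G'N$ and $\omega_W\in\mathcal C_k$, we get
$$\tilde S=\bigoplus_{T\in\operatorname{Hom}(Z,Y)}\tilde S_{Y\oplus Z,\beta_T},\quad\text{with summands of equal dimension.} \tag{6.1}$$

The extension $\tilde S$ gives $eFJ\cong\operatorname{End}(S)\otimes F[G_W\times G']$. For any $G$-module $\pi$,
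$$e\pi\cong\tilde S\otimes\Phi(\pi),\qquad\Phi(\pi)=\operatorname{Hom}_N(\tilde S,e\pi),$$
and $\Phi$ is an exact functor to $G_W\times G'$-modules.

**Lemma 6.2.** *If $\pi\in\mathcal C_k$, then $G'^\circ$ acts trivially on $\Phi(\pi)$.*

*Proof.* Let $0\ne z\in V'$ be isotropic, and choose a maximal isotropic $R\subset V'$ containing it. Put $X=Y\oplus R$ and $\beta=\gamma\perp0$. By (6.1), there is a nonzero $\xi\in\tilde S_{X,\beta}$.

Suppose $U_R$ acts on a nonzero $m\in\Phi(\pi)$ by $\psi_\alpha$. Then $U_X$ acts on $\xi\otimes m$ by $\psi_{\gamma\perp\alpha}$, which has rank $k+\operatorname{rank}\alpha$. Thus $\alpha=0$, and $\xi\otimes\Phi(\pi)\subset\pi_{X,\beta}$.

Apply Lemma 4.1 to $\pi$ and to $\omega_W$. The group $N_z\cap G'$ fixes both $\xi\otimes\Phi(\pi)$ and $\xi$ pointwise. So it acts trivially on $\Phi(\pi)$. These groups generate $G'^\circ$. ∎

**Proposition 6.3.** *We have $eAe\cong\operatorname{End}(S)\otimes F[G_W\times\Delta]$. Moreover, $\Phi(\omega_W\otimes F[\Delta])$ is the regular module of $G_W\times\Delta$.*

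*Proof.* The space $e\omega_W$ is the sum of the summands indexed by the isometries $T:Y\to W$. The group $G_W$ permutes these simply transitively. Hence
$$e\omega_W=\operatorname{Ind}_{G'N}^J\tilde S=\tilde S\otimes F[G_W].$$
It follows that $\Phi(\omega_W\otimes F[\Delta])=F[G_W]\otimes F[\Delta]$. This is a transitive permutation module for $G_W\times G'$ with point stabilizer $G'^\circ$, which proves the second assertion.

By Corollary 5.2, $eFJ\to eAe$ is surjective. By Lemma 6.2 with $\pi=A$, it factors through $\operatorname{End}(S)\otimes F[G_W\times\Delta]$. That algebra acts faithfully on $e(\omega_W\otimes F[\Delta])$, and $\omega_W\otimes F[\Delta]$ is an $A$-module. So the induced map is also injective. ∎

## 7. Proofs of Theorems A and B

**Theorem B.** If there is no partner space of dimension $k$, then $\mathcal C_k=\mathcal C_{k-1}$. This follows from Lemma 2.1 in type Sp, and from the evenness of alternating ranks in type O.

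Otherwise, choose on $Y$ one nondegenerate form from each isometry class, and let $f$ be the sum of their idempotents. An $A$-module lies in $\mathcal C_{k-1}$ exactly when $f$ kills it. By the standard theory of idempotents, $\pi\mapsto f\pi$ identifies $\mathcal C_k/\mathcal C_{k-1}$ with $fAf$-mod. It also gives a bijection from the simple $A$-modules not killed by $f$ to the simple $fAf$-modules.

By Corollary 5.2 and Proposition 6.3, $fAf$ is the product over $W$ of matrix algebras over $F[G_W\times\Delta]$. This proves the theorem. The module $\eta(W,\sigma,\chi)$ is characterized by $\Phi(\eta(W,\sigma,\chi))=\sigma\boxtimes\chi$. ∎

**Theorem A(1).** By (3.1), we need only consider $k=\operatorname{rk}_U\pi<r$. By Theorem B, $\Phi(\pi)$ is simple for some $W$ of dimension $k$. It is thus a composition factor of the regular module $\Phi(\omega_W\otimes F[\Delta])$.

By exactness and the bijection on simple modules, $\pi$ is a composition factor of $\omega_W\otimes F[\Delta]$. Hence it is a composition factor of $\chi'\otimes\omega_W$ for some character $\chi'$ of $\Delta$. Therefore $\operatorname{rk}_\Theta\pi\le k$. ∎

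**Theorem A(2).** In the Grothendieck group, a basic module of $G_m$ restricts to a multiple of a basic module of $G$ of the same weight. Every basic module of $G$ arises in this way. Moreover, $\Delta$ embeds in the abelian group $G_m/G_m^\circ$, so its characters are exactly the restrictions of the characters of that group.

So for every $m$, $\pi$ occurs in the restriction of a simple $G_m$-module of theta rank at most $\operatorname{rk}_\Theta\pi$. By (3.1), $\operatorname{rk}_A\pi\le\operatorname{rk}_\Theta\pi$.

Conversely, put $k=\operatorname{rk}_A\pi$. Take $m$ large, so that $G_m$ is not exceptional, $k$ is less than the value of $r$ for $G_m$, and $\pi$ occurs in the restriction of a simple $\pi_m$ with $\operatorname{rk}_U\pi_m\le k$. Part 1 gives $\operatorname{rk}_\Theta\pi_m\le k$. Restricting to $G$ gives $\operatorname{rk}_\Theta\pi\le k$. ∎

## 8. Proof of Theorem C

Let $\pi=\eta(W,\sigma,\chi)$, and let $X\supset Y$ be maximal isotropic. Put
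$$b=|G_W|^{-1}\prod_{i=0}^{k-1}(|K|^n-|K|^i).$$
This is the number of $G_W$-orbits on surjections $X\to W$. It is also the number of forms on $X$ whose quotient by the radical is isometric to $W$. These forms make up one $P_X$-orbit.

**Lower bound.** We have $\dim e\pi=|K|^{k(n-k)+kd/2}\dim\sigma$. The group $N$ permutes transitively the $|K|^{k(n-k)}$ rank $k$ extensions $\beta$ of $\gamma$ to $X$. So each $\pi_{X,\beta}$ has dimension $|K|^{kd/2}\dim\sigma$. Summing over the $b$ forms in the orbit gives $\dim\pi\ge D$.

**A dual pair module.** Apply §6 to the sum of $V$ and $k$ hyperbolic planes, with $V$ in the role of $V'$. Restrict the resulting $\tilde S$ to $G_W\times G$, and call this module $\Xi$.

By (6.1), $\Xi$ has type $W$ as a $G$-module, and $h\Xi_T=\Xi_{hT}$ for $h\in G_W$. For a simple $G_W$-module $\sigma'$, let $\Theta(\sigma')=(\Xi\otimes\sigma')_{G_W}$ be the module of coinvariants.

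In §§6–7, the proof that $\pi$ occurs in a twist of $\omega_W$ used only that $\omega_W$ has type $W$. So $\pi$ is a composition factor of some $\chi'\otimes\Xi$. A composition series of $FG_W$ gives a filtration of $\Xi=(\Xi\otimes FG_W)_{G_W}$ whose factors are quotients of modules $\Theta(\sigma')$. Hence $\pi$ is a composition factor of some $\chi'\otimes\Theta(\sigma')$.

We claim that $\dim\sigma'=\dim\sigma$. The space $M=\Phi(\Xi)$ is a sum of lines indexed by the isometries $Y\to W$. It carries two commuting actions of $G_W$, each simply transitive on those lines. So each action is regular, and each copy of $FG_W$ is the full commutant of the other.

Consequently $\Phi(\Theta(\sigma'))=(M\otimes\sigma')_{G_W}$ is simple of dimension $\dim\sigma'$. A twist of it has $\Phi(\pi)$ as a subquotient, which proves the claim.

Decomposing $\Xi$ with respect to $X$ now gives
$$\dim\pi\le\dim\Theta(\sigma')\le|K|^{kd/2}\dim\sigma\cdot\#\bigl(G_W\backslash\operatorname{Hom}(X,W)\bigr). \tag{8.1}$$

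**Counting orbits.** Let $c_j$ be the number of forms on $K^j$. In the three types it equals $q^{j(j+1)/2}$, $q^{j^2}$ and $q^{j(j-1)/2}$. Put $a_j=\binom nj_{|K|}c_j$, using Gaussian binomial coefficients.

By Witt's theorem, the orbit of $T:X\to W$ is determined by $\ker T$ and $T^*\gamma$. So the maps of rank $j$ form at most $a_j$ orbits. For $1\le j\le k\le n-1$,
$$\frac{a_{j-1}}{a_j}=\frac{|K|^j-1}{|K|^{n-j+1}-1}\cdot\frac{c_{j-1}}{c_j}\le\frac q{q^{n-j+1}-1}\le\frac43q^{k-n}\le\frac23.$$
Hence $\sum_{j<k}a_j\le4q^{k-n}a_k$.

The order formulas give $|GL_k(K)|\ge|K|^{k^2}/4$ and $|G_W|\le3|K|^{k^2}/c_k$. Therefore
$$b=\binom nk_{|K|}\frac{|GL_k(K)|}{|G_W|}\ge\frac{a_k}{12}. \tag{8.2}$$
The total number of orbits is thus at most $(1+48q^{k-n})b$. With (8.1), this proves the upper bound.

**Modules of $U$-rank $r$.** Such a module contains a whole $GL(X)$-orbit of characters of rank $r$. The computation (8.2) shows that this orbit has at least $a_r/12$ elements. The computation also covers quadratic forms of odd rank $r$ with $q$ even, whose isometry group is $Sp_{r-1}(q)$.

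Finally, $a_r\ge c_n=|U_X|$. This is clear if $r=n$. If $r=n-1$, we are in type O, and $a_r\ge q^{n-1}c_{n-1}=c_n$. So a simple module of dimension less than $|U_X|/12$ has low $U$-rank, and Theorem B applies to it. ∎

## 9. The two exceptions

Take $F=\mathbb C$.

The quotient of $U_3(2)=3^{1+2}{:}SL_2(3)$ by the subgroup generated by its transvections is the alternating group $A_4$. Its irreducible character of degree 3 has $U$-rank $0<r=1$. It is not linear, so its theta rank is positive.

For $Sp_6(2)$, the quadratic forms of rank 3 on $\mathbb F_2^3$ make up a single orbit of size 28. So both irreducible characters of degree 21 have $U$-rank at most $2<r=3$. The two basic modules decompose as $1+1+27+35$ and $7+15+21+21$, with the same character of degree 21 occurring twice [At, GT]. The other character of degree 21 therefore has theta rank greater than 2.
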